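# Descartes' rule over prime fields: the exponent 1 − 2/t, and a disproof of Kelley's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\in\mathbb F_p[x]$ have $t$ terms and vanish on no coset of a nontrivial subgroup of $\mathbb F_p^*$. We prove that $f$ has $O_t(p^{1-2/t})$ roots. The previous exponent, $1-1/(t-1)$, dates from 2000 and is sharp over general finite fields. We also disprove Kelley's conjecture that $f$ has $O(t\log p)$ roots. It fails already for $t=4$, and no bound polynomial in $t$ and $\log p$ holds.

## 1. Introduction

Over the reals, Descartes' rule bounds the number of roots of a polynomial in terms of its number of terms. For $f\in\mathbb F_q[x]$ with $t$ terms, let $R(f)$ be the number of roots in $\mathbb F_q^*$. Let $C(f)$ be the largest size of a coset of a subgroup of $\mathbb F_q^*$ on which $f$ vanishes, with $C(f)=0$ if there are no roots.

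### Previous results

The best known general bound is
$$R(f)\le 2(q-1)^{1-\frac1{t-1}}\,C(f)^{\frac1{t-1}}. \tag{1}$$
This form is due to Kelley [Ke]. The exponent goes back to Canetti, Friedlander, Konyagin, Larsen, Lieman and Shparlinski [CFK]; see also Bi, Cheng and Rojas [BCR]. Kelley and Owen [KO] improved the constant for $t=3$. Cheng, Gao, Rojas and Wan [CGRW] showed that (1) is sharp up to the factor 2 when $q$ is a $(t-1)$-st power.

For a prime $p$, let $R_{p,t}$ be the maximum of $R(f)$ over $t$-nomials of degree less than $p-1$ with $C(f)\le1$. It is known that $R_{p,3}\gg\log p/\log\log p$ for infinitely many $p$ (see [CGRW]). These papers leave two problems open.

* **Problem A** [KO, Ke, CGRW]. Can the exponent in (1) be lowered over prime fields?
* **Problem B** (Kelley's conjecture [Ke]). Is $R_{p,t}=O(t\log p)$?

### New results

The answer to Problem A is yes, for every $t\ge 3$.

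**Theorem 1.** Let $k$ be a field of characteristic $p$, and let $G\subset k^*$ be a subgroup of order at most $p$. Let $f\neq0$ be a Laurent polynomial over $k$ with at most $t$ terms, where $t\ge2$. With roots and cosets taken in $G$,
$$R(f)\ll_t |G|^{1-2/t}\,C(f)^{2/t}.$$
In particular, $R_{p,t}\ll_t p^{1-2/t}$.

This follows from a bound for unit equations. Call a solution of $x_1+\dots+x_n=1$ *nondegenerate* if no nonempty subsum of the $x_i$ vanishes.

**Theorem 2.** Let $k$ have characteristic $p$ and let $n\ge2$. Let $H\subset(k^*)^n$ be a subgroup of order $N\le p$. Then every coset of $H$ contains $O_n\big(N^{(n-1)/(n+1)}\big)$ nondegenerate solutions of $x_1+\dots+x_n=1$.

The answer to Problem B is no.

**Theorem 3.** There is an absolute constant $c>0$ with the following properties.

(a) For infinitely many primes $p$, we have $R_{p,4}\ge c\,(\log p/\log\log p)^2$.

(b) For each $0<\eta<1$ there are infinitely many primes $p$ such that $R_{p,t}\ge p^{c\eta}$ for some $t\le(\log p)^{1+\eta}$.

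The smallest cases of Theorem 1 are accessible to existing tools, although I have not seen them recorded. The case $t=3$ follows from the gcd bound of Corvaja and Zannier [CZ], or from Lewko's Szemerédi–Trotter theorem [Le]. The case $t=4$ can then be obtained from Rudnev's point–plane theorem [Ru]. For general $t$, reducing to curves and using [CZ] appears to give only the weaker exponent $1-\frac4{3(t-1)}$. Our proof uses none of these results.

I do not claim that $1-2/t$ is optimal. The logarithmic conjectures for trinomials in [CGRW, KO] remain open.

### Method

The starting point is the way Macourt, Shkredov and Shparlinski [MSS] spread an equation along multiplicative subgroups. They use this in two forms.

First, writing the variable as a product of subgroup variables turns a sparse polynomial into one whose terms depend on different variables. Running this backwards gives Theorem 3.

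Second, one line rich in subgroup points generates a whole orbit of rich lines, which Stepanov's method and incidence bounds control. For Theorem 2 we apply the polynomial method to the orbit of a hyperplane. As in [Le], the auxiliary polynomials depend on both a point and a hyperplane through it.

The difficulty in higher dimensions is that the solutions may concentrate on subvarieties. We handle this with a zero estimate in the style of Philippon [Ph] and Faltings [Fa]. The exponent in Theorem 2 is the one in Andrews' theorem on vertices of lattice polytopes.

## 2. Proof of Theorem 3

Write $\mu_m$ for the subgroup of order $m$ in $\mathbb F_p^*$. Let $b>1$ be odd and squarefree, and let $j\ge2$. By Linnik's theorem there is a prime $p\equiv1+b\pmod{b^j}$ with $\log p\ll j\log b$. Since $1+b$ is even, $p>b^j$.

Then $p-1=bm$ with $\gcd(b,m)=1$, so
$$\mathbb F_p^*=\mu_m\times\prod_{q\mid b}\mu_q ,$$
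where $q$ runs over primes. The projections to the factors are power maps. Hence a monomial in the components of $x$ is a monomial in $x$, whose exponent we reduce modulo $p-1$.

Every subgroup of prime order lies in one factor. So to prove $C(f)\le1$ it suffices to check cosets of prime order, along each of which only one component varies.

**(a)** Take large primes $q<r<2q$, and put $b=qr$ and $j=4r$. Then $\log p\asymp r\log r$.

The group $\mu_m$ consists of the nonzero $b$-th powers. By Weil's bound for multiplicative character sums, the number of $\alpha\in\mathbb F_p$ with $\alpha+\mu_q\subset\mu_m$ is at least $pb^{-q}-2q\sqrt p>1$. Choose such an $\alpha\ne0$. In the same way choose $\beta\neq0$ with $\beta+\mu_r\subset\mu_m$.

For $x=(y,\zeta,\omega)\in\mu_m\times\mu_q\times\mu_r$, put
$$f(x)=y(\alpha+\zeta)-(\beta+\omega).$$
This has four terms. Each pair $(\zeta,\omega)$ gives exactly one root, since $(\beta+\omega)/(\alpha+\zeta)\in\mu_m$. Thus
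$$R(f)=qr\asymp(\log p/\log\log p)^2.$$
Since $f$ is injective in each component separately, $C(f)=1$.

**(b)** Let $q_1,\dots,q_s$ be the primes in $(M,2M]$, with $M$ large. Put $b=q_1\cdots q_s$ and $j=2$. Then $s\asymp M/\log M$ and $\log p\asymp M$.

Let $D=\lfloor M^\eta\rfloor$, and let $P_i$ be a polynomial of degree $D$ with $D$ distinct roots in $\mu_{q_i}$. For $x=(y,\zeta_1,\dots,\zeta_s)$, put
$$f(x)=y-1+P_1(\zeta_1)+\dots+P_s(\zeta_s).$$
This has at most $sD+2\le(\log p)^{1+\eta}$ terms and at least $D^s\ge p^{c\eta}$ roots. It is injective in $y$, and $P_i$ is nonconstant on $\mu_{q_i}$ because $0<D<q_i$. So $C(f)=1$. ∎

## 3. Algebraic tools

In Sections 3 and 4, $k$ is algebraically closed of characteristic $p$. We use Bézout's theorem and the following standard facts.

**(F1)** The Hilbert function of an irreducible projective variety of dimension $w$ and degree $\Delta$ is at most $\Delta\binom{D+w}{w}$ in every degree $D$ [Ch]. It is asymptotic to $\Delta D^w/w!$.

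**(F2)** (Bernstein's inequality; see [Mo, Ch. VII] for arbitrary characteristic.) Let $F_1,\dots,F_m$ be Laurent polynomials in $m$ variables over a field, with exponents in dilates $s_1P,\dots,s_mP$ of a convex body $P$. The local algebra at an isolated closed point of their zero scheme in the torus has dimension at most $m!\,s_1\cdots s_m\operatorname{vol}P$ over that field.

**(F3)** (Scheja–Storch [SS, §3]; see also [BMP, §4].) Let $\xi$ be an isolated zero of $F_1,\dots,F_m$ in $m$ variables, with local algebra $\mathcal A_\xi$. Suppose
$$F_i(x)-F_i(x')=\sum_jG_{ij}(x,x')(x_j-x_j').$$
Then $\det(G_{ij})$ is a tensor of full rank in $\mathcal A_\xi\otimes_k\mathcal A_\xi$.

**(F4)** Let $\mathcal O$ be a Noetherian local ring of dimension $g$, with a system of parameters $L_1,\dots,L_g$. If $\mathfrak p$ is a prime with $\dim\mathcal O/\mathfrak p=g$, then
$$\operatorname{length}\mathcal O/(L_1,\dots,L_g)\ge\operatorname{length}\mathcal O_{\mathfrak p}.$$
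See [Ma, Theorems 14.7 and 14.10].

**Lemma 4 (interpolation).** Let $Q\subset\mathbb R^m$ be a convex body containing $[-1,1]^m$. Let $J$ be an ideal generated by Laurent polynomials with exponents in $Q$, and let $\Xi$ be a finite set of isolated zeros of $J$ in $(k^*)^m$. Then the Laurent polynomials with exponents in $2mQ$ map onto $\bigoplus_{\xi\in\Xi}\mathcal O_\xi/J$.

*Proof.* The points of $\Xi$ remain isolated zeros of $m$ general linear combinations $F_1,\dots,F_m$ of the generators. So we may assume $J=(F_1,\dots,F_m)$.

For $u\in Q\cap\mathbb Z^m$, choose a lattice path $0=u_0,u_1,\dots,u_L=u$ with unit coordinate steps that stays within sup-distance 1 of the segment $[0,u]$. It lies in $2Q$. Telescope $x^u-x'^u$ through the monomials $x^{u_i}x'^{\,u-u_i}$. Each step contributes $\pm(x_j-x_j')$ times a monomial whose $x$-exponent is on the path. We may therefore choose the $G_{ij}$ in (F3) with $x$-exponents in $2Q$. Then $\Gamma=\det(G_{ij})$ has $x$-exponents in $2mQ$.

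Put $\mathcal A=\bigoplus_\xi\mathcal A_\xi$. By Cramer's rule, $(x_j-x_j')\Gamma=0$ in $\mathcal A\otimes\mathcal A$ for all $j$. So $\Gamma$ vanishes in $\mathcal A_\xi\otimes\mathcal A_{\xi'}$ when $\xi\ne\xi'$. By (F3), it has full rank in $\mathcal A\otimes\mathcal A$. Hence the $x$-monomials occurring in $\Gamma$ span $\mathcal A$. ∎

The next lemma is the usual multiplicity estimate from the theory of zero estimates.

**Lemma 5.** Let $\partial_1,\dots,\partial_d$ be commuting derivations of a Noetherian $k$-algebra $\mathcal R$. Let $\mathfrak p$ be a prime ideal and let $\ell<p$. Define the ideal
$$\mathfrak q=\{S:\ \partial^\alpha S\in\mathfrak p\text{ for all }|\alpha|\le\ell\}.$$
Let $r$ be the rank, over the fraction field of $\mathcal R/\mathfrak p$, of the vectors $(\partial_1S,\dots,\partial_dS)$ with $S\in\mathfrak p$. Then $\mathfrak p^{\ell+1}\subset\mathfrak q\subset\mathfrak p$, and $\mathcal R_{\mathfrak p}/\mathfrak q\mathcal R_{\mathfrak p}$ has length at least $\binom{\ell+r}r$.

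*Proof.* The inclusions follow from Leibniz's rule. Work in $\mathcal R_{\mathfrak p}$. After renumbering the derivations, choose $g_1,\dots,g_r$ in the maximal ideal with $\partial_ig_j\equiv\delta_{ij}\pmod{\mathfrak p}$ for $i,j\le r$. For $\alpha,\beta\in\mathbb N^r$ with $|\alpha|\le|\beta|$, and any $c\in\mathcal R_{\mathfrak p}$,
$$\partial^\alpha(cg^\beta)\equiv c\,\alpha!\,\delta_{\alpha\beta}\pmod{\mathfrak p}.$$
Adjoin the $g^\alpha$ with $|\alpha|\le\ell$ to $\mathfrak q$ one at a time, in order of nonincreasing degree. Each step enlarges the ideal: $\partial^\alpha$ maps the preceding ideal into $\mathfrak p$, while $\partial^\alpha g^\alpha\equiv\alpha!\ne0$. ∎

Put $T=(k^*)^n$, $d=n-1$ and $V=\{x\in T:\sum x_i=1\}$. Products in $T$ are coordinatewise. The degree of a subvariety of $T$ means the degree of its closure in $\mathbb P^n$.

**Lemma 6.** If $h\in T\setminus\{1\}$ and $h^jx\in V$ for all $j\ge0$, then $x$ is degenerate.

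*Proof.* We have $\sum_\zeta\zeta^j\sum_{i:h_i=\zeta}x_i=1$ for all $j$. By Vandermonde, the inner sum vanishes for every $\zeta\neq1$. ∎

## 4. Proof of Theorem 2

We may assume $k$ is algebraically closed. Implied constants depend only on $n$. Let $X$ be the set of nondegenerate points of $V\cap aH$, where $aH$ is the given coset.

### 4.1. Parameters

The lattice $\Lambda=\{v\in\mathbb Z^n:h^v=1\text{ for all }h\in H\}$ has index $N$, and
$$H=\{y\in T:y^v=1\text{ for all }v\in\Lambda\}.$$
Choose a reduced basis $v_1,\dots,v_n$ of $\Lambda$. Its Euclidean lengths $\lambda_i\ge1$ satisfy $N\le\prod\lambda_i\ll N$.

By continuity and monotonicity there is a unique $A\ge1$ with
$$A\prod_i\min(A,\lambda_i)=\prod_i\lambda_i .$$
Put $\theta_i=\min(1,A/\lambda_i)$. Then
$$N^{1/(n+1)}\le A\ll N,\qquad \prod_i\theta_i=\frac1A,\qquad\prod_i\min(A,\lambda_i)\ll\frac NA. \tag{2}$$
It suffices to prove $|X|\ll N/A^2$. We may assume that $A$ exceeds any given constant, since otherwise $N$ is bounded.

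Define the zonotope
$$P=[-1,1]^n+\sum_i[-\theta_i,\theta_i]\,v_i .$$
Its points have norm $O(A)$. The volume of a zonotope is a sum of absolute determinants of its generators, and $\theta_i\lambda_i=\min(A,\lambda_i)\ge1$. So every coordinate projection $\pi$, including the identity, satisfies
$$\operatorname{vol}\pi(P)\ll N/A. \tag{3}$$

### 4.2. The main proposition

**Proposition 7.** There are integers $K,C_0\ge 2$, depending only on $n$, with the following property. Let $e\ge C_0A$ be an integer. Let $W\subset V$ be an irreducible subvariety of dimension $w\ge1$ and degree $\Delta$ such that
$$\deg(W')\,e^{\dim W'}\ge\Delta e^w\quad\text{for every irreducible $W'$ with }W\subset W'\subset V. \tag{4}$$
Then some polynomial of degree less than $Ke$ vanishes on $X\cap W$ but not on $W$.

*Proof.* Put $s_0=2$, $s_{i+1}=4ns_i+1$, $s_*=s_{2n}$ and $K=2n(s_*+2n)+1$. Suppose the conclusion fails. In particular, $W$ contains a point of $X$.

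Let $\ell=\lfloor\varepsilon A\rfloor$, where the small constant $\varepsilon=\varepsilon(n)$ is fixed in Step 4. We may assume $\ell\ge\varepsilon A/2\ge1$ and $\ell\le e$. Since $A\ll N\le p$, we may also assume $2n\ell<p$. The implied constants in Steps 1–4 do not depend on $\varepsilon$.

We work on $T\times T$, with coordinate ring $\mathcal R=k[y^{\pm1},z^{\pm1}]$. Think of $y$ as a point and $z$ as a hyperplane. They are incident when
$$\Phi=\sum y_iz_i-1$$
vanishes. The group $H$ acts by $h(y,z)=(hy,h^{-1}z)$. The derivations
$$\partial_i=z_n\frac{\partial}{\partial y_i}-z_i\frac{\partial}{\partial y_n}\qquad(1\le i\le d)$$
commute and kill $\Phi$ and all $z_j$. The action of $H$ multiplies each $\partial_i$ by a scalar.

Put $Q=\ell P\times[-e,e]^n$, and let $\mathcal R(s)$ be the span of the monomials with exponents in $sQ$. For $|\alpha|\le\ell$ we have $\partial^\alpha\mathcal R(s)\subset\mathcal R(s+1)$. Define
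$$Y=\{(h,h^{-1}x):h\in H,\ x\in W\},$$
and for $0\le i\le2n$ define the $H$-invariant ideals
$$\mathfrak a_i=\{S\in\mathcal R:\ \partial^\alpha S|_Y=0\text{ for all }|\alpha|\le(2n-i)\ell\}.$$

**Step 1: vanishing on $Y$ imposes few conditions.** We claim that for all $i$ and all $s\le s_*$,
$$\dim\ \mathcal R(s)/(\mathfrak a_i\cap\mathcal R(s))\ll N\ell^d\Delta A^w. \tag{5}$$
It suffices to treat $i=0$ and $s=s_*$. Suppose that $S\in\mathcal R(s_*)$ satisfies
$$(\partial^\alpha S)(z^{-1}x,z)=0\qquad(z\in aH,\ x\in W,\ |\alpha|\le2n\ell). \tag{6}$$
Fix $h\in H$ and $|\alpha|\le 2n\ell$. For $x\in X\cap W$ we may take $z=h^{-1}x$ in (6). So the Laurent polynomial $x\mapsto(\partial^\alpha S)(h,h^{-1}x)$ vanishes on $X\cap W$. After multiplication by a monomial it is a polynomial of degree less than $Ke$. By our supposition it vanishes on $W$. Thus (6) implies $S\in\mathfrak a_0$.

We now count the linear conditions in (6). Fix $z$ and use the coordinates $x=yz$. Then $\partial_i=z_iz_n(\partial/\partial x_i-\partial/\partial x_n)$, so up to scalars the $\partial_i$ are the coordinate vector fields on $V$.

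At a general point $W$ is smooth, and some $d-w$ of these fields are transverse to it. Since $2n\ell<p$, it suffices to impose (6) for derivatives in these directions. Indeed, the restriction to $V$ then vanishes to order greater than $2n\ell$ along $W$, which gives (6) for all $\alpha$.

There are $O(\ell^{d-w})$ such derivatives. Each has $x$-exponents of size $O(\ell A)$, so by (F1) its vanishing on $W$ costs $O(\Delta(\ell A)^w)$ conditions. Summing over the $N$ values of $z$ proves (5).

**Step 2: a stable component.** Let $I_i$ be the ideal generated by $\mathfrak a_i\cap\mathcal R(s_i)$. These ideals increase with $i$, are $H$-invariant, contain $\Phi$, and vanish on $\{1\}\times W$.

Consider the largest dimension of a component of the zero set of $I_i$ that contains $\{1\}\times W$. This number is nonincreasing in $i$ and lies in $[1,2n-1]$. So for some $i<2n$ the zero sets of $I_i$ and $I_{i+1}$ have a common component $Z\supset\{1\}\times W$. Fix this $i$.

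Let $g=\dim Z$, let $\mathfrak p$ be the ideal of $Z$, and let $\mathcal Z=\bigcup_{h\in H}hZ$. Let $\mathfrak q_{hZ}$ be the ideal attached by Lemma 5 to the prime ideal of $hZ$, and put $\mathfrak q=\bigcap_h\mathfrak q_{hZ}$.

If $S\in\mathfrak a_i\cap\mathcal R(4ns_i)$ and $|\alpha|\le\ell$, then $\partial^\alpha S\in\mathfrak a_{i+1}\cap\mathcal R(s_{i+1})$, so $\partial^\alpha S$ vanishes on $\mathcal Z$. Hence
$$\mathfrak a_i\cap\mathcal R(4ns_i)\subset\mathfrak q,\qquad\text{and in particular }I_i\subset\mathfrak q. \tag{7}$$
Let $\mu$ be the length of
$$\mathcal B=\mathcal R_{\mathfrak p}/\mathfrak q\mathcal R_{\mathfrak p}=\mathcal R_{\mathfrak p}/\mathfrak q_Z\mathcal R_{\mathfrak p}.$$
By symmetry, $\mathfrak q$ has this length along every component of $\mathcal Z$.

**Step 3: an upper bound for the degree of $\mathcal Z$.** Embed $T\times T$ in projective space by the monomials of $\mathcal R(2)$, and write $\deg_Q$ for degree in this embedding.

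General $L_1,\dots,L_g\in\mathcal R(2)$ cut $\mathcal Z$ in a set $\Xi$ of $\deg_Q\mathcal Z$ distinct points, none on a component of the zero set of $I_i$ outside $\mathcal Z$. These points are isolated zeros of $I_i+(L_1,\dots,L_g)$.

Apply Lemma 4 with the body $s_iQ$ and $m=2n$. Since $I_i\subset\mathfrak q$, the space $\mathcal R(4ns_i)$ maps onto
$$\bigoplus_{\xi\in\Xi}\mathcal O_\xi/(\mathfrak q,L_1,\dots,L_g).$$
By (F4), each summand has dimension at least $\mu$. By (7), the map kills $\mathfrak a_i\cap\mathcal R(4ns_i)$. So (5) gives
$$\mu\deg_Q\mathcal Z\ll N\ell^d\Delta A^w. \tag{8}$$

**Step 4: separability.** Let $B$ be the closure of the projection of $Z$ to the $z$-torus, and let $\varphi=g-\dim B$. We claim that
$$\mu\gg\ell^{d-\varphi}. \tag{9}$$
This is the essential use of the hypothesis $N\le p$.

The $k(B)$-derivations of $k(Z)$ are the fields $\sum c_j\,\partial/\partial y_j$, with $c_j\in k(Z)$, that kill $\mathfrak p$. Killing $\Phi$ means being a combination of $\partial_1,\dots,\partial_d$. So these derivations form a space of dimension $d-r$, with $r$ as in Lemma 5. This dimension is at least the transcendence degree $\varphi$. Write $d-r=\varphi+\sigma$ with $\sigma\ge0$.

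Split the coordinates as $y=(y',y'')$, where the $\varphi$ coordinates $y'$ form a transcendence basis of $k(Z)/k(B)$. Put $F=k(B)(y')$. The finite extension $k(Z)/F$ has at least $\sigma$ independent derivations, so $[k(Z):F]\ge p^\sigma$.

The $\partial_j$ kill functions of $z$, so the ideal of $B$ lies in $\mathfrak q_Z$. Hence $\mathcal B$ is a quotient of the local ring of $F[y''^{\pm1}]$ at the maximal ideal induced by $\mathfrak p$, and
$$\dim_F\mathcal B=\mu\,[k(Z):F]\ge\mu p^\sigma .$$

This maximal ideal is an isolated zero of $I_i$, because $\mathfrak p$ is minimal over $I_i$. There are $d-\varphi+1$ variables $y''$, and $\Phi$ is nonzero in $F[y''^{\pm1}]$. So the maximal ideal is already an isolated zero of $\Phi$ together with $d-\varphi$ general elements of $\mathfrak a_i\cap\mathcal R(s_i)$. All of these vanish in $\mathcal B$.

Let $\pi$ be the projection to the $y''$-exponents. The exponents of $\Phi$ lie in $\pi(P)$, and those of the other equations lie in $s_i\ell\,\pi(P)$. By (F2) and (3),
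$$\mu p^\sigma\ll\ell^{d-\varphi}N/A .$$
Lemma 5 gives $\mu\gg\ell^r=\ell^{d-\varphi-\sigma}$. Therefore
$$(p/\ell)^\sigma\ll N/A\le p/A.$$
If $\sigma\ge1$, this forces $A\ll\ell\le\varepsilon A$, which is false for small $\varepsilon$. Fix such an $\varepsilon$. Then $\sigma=0$, and (9) follows.

Combining (8) and (9),
$$\deg_Q\mathcal Z\ll N\ell^\varphi\Delta A^w. \tag{10}$$

**Step 5: a lower bound for the degree of $\mathcal Z$.** Let $\{1\}\times W'$ be a component of $Z\cap\{y=1\}$ containing $\{1\}\times W$, and put $w'=\dim W'$. Then $W\subset W'\subset V$. We claim that
$$\deg_Q\mathcal Z\gg N\ell^\varphi\deg(W')\,e^{w'}. \tag{11}$$

Every lattice point $u\in mQ$ is the sum of the $m$ lattice points $\lfloor \nu u/m\rfloor-\lfloor(\nu-1)u/m\rfloor$, $1\le\nu\le m$, all of which lie in $2Q$. So, as $m\to\infty$ with all other data fixed,
$$\dim\mathcal R(m)|_{\mathcal Z}\le\big(\deg_Q\mathcal Z/g!+o(1)\big)m^g. \tag{12}$$
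The same holds with $Z$ in place of $\mathcal Z$.

Let $\mathcal M_m$ be a set of monomials $z^u$ forming a basis for the restrictions to $W'$ of polynomials of degree at most $me$. Then
$$|\mathcal M_m|\sim\deg(W')(me)^{w'}/w'!.$$
Put $j=g-w'$. Since $W'\subset B$, we have $j\ge\varphi$.

*Case 1: $j=\varphi$.* Here $B=W'$, so the projection of $hZ$ has closure $h^{-1}W'$. Since $W'$ contains a nondegenerate point, Lemma 6 shows that these $N$ varieties are distinct. The group $H$ acts linearly in our embedding, so $\deg_Q\mathcal Z=N\deg_QZ$.

The functions $z^uy'^\beta$, with $z^u\in\mathcal M_m$ and $0\le\beta_\nu\le m\ell$, lie in $\mathcal R(m)$. They are linearly independent on $Z$, because $y'$ is algebraically independent over $k(B)$. Now (12) for $Z$ gives (11).

*Case 2: $j\ge\varphi+1$.* Let $(\mathcal O,\mathfrak m)$ be the local ring of $Z$ along $\{1\}\times W'$. It has dimension $j$ and residue field $k(W')$. The functions $U_\nu=y^{v_\nu}-1$, $1\le\nu\le n$, have common zero set $H\times T$. So they generate an $\mathfrak m$-primary ideal $\mathfrak n$ of $\mathcal O$.

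The graded $k(W')$-algebra $\bigoplus_b\mathfrak n^b/\mathfrak m\mathfrak n^b$ has dimension $j$ and is generated by the classes of the $U_\nu$. Hence there is a set $J$ of $j$ indices whose classes are algebraically independent.

Fix $N$ representatives $\gamma$ of $\mathbb Z^n/\Lambda$, and consider the functions
$$y^\gamma z^u\prod_{\nu\in J}U_\nu^{\beta_\nu},\qquad z^u\in\mathcal M_m,\quad0\le\beta_\nu\le m\ell\theta_\nu. \tag{13}$$
They lie in $\mathcal R(m+m_0)$ for some $m_0$ independent of $m$. We show that they are linearly independent on $\mathcal Z$.

The function (13) transforms under $H$ by the character $h^{\gamma-u}$. Since $\mathcal Z$ is $H$-invariant, it suffices to exclude a relation within a single character. In such a relation each $u$ determines $\gamma=\gamma(u)$. In $\mathcal O$ the relation reads
$$\sum_\beta c_\beta U^\beta=0,\qquad c_\beta=\sum_uc_{u,\beta}\,y^{\gamma(u)}z^u,\quad c_{u,\beta}\in k .$$
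The residue of $c_\beta$ in $k(W')$ is $\sum_uc_{u,\beta}z^u$, which is nonzero unless all the $c_{u,\beta}$ vanish. Let $b$ be the least $|\beta|$ with a nonzero coefficient. Reducing modulo $\mathfrak m\mathfrak n^b$ contradicts the choice of $J$. This proves independence.

We have $\prod_{\nu\in J}\theta_\nu\ge1/A$ by (2), so there are at least $N|\mathcal M_m|(m\ell)^j/A$ functions (13). Also $\ell^j/A\ge\ell^{\varphi+1}/A\gg\ell^\varphi$. Again (12) gives (11).

**Conclusion.** By (4), (10) and (11), we have $e^w\ll A^w$, with a constant independent of $e$. Since $w\ge1$ and $e\ge C_0A$, this is a contradiction for large $C_0$. ∎

### 4.3. Counting the solutions

Put $\rho_w=K^{n-w}\lceil C_0A\rceil$ for $1\le w\le n$. Give an irreducible subvariety $W\subset V$ the weight
$$\deg(W)\,\rho_1\cdots\rho_{\dim W}.$$
Weights are positive integers, and points have weight 1. Choose a finite cover of $X$ by irreducible subvarieties of $V$ with least total weight.

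Suppose a member $W$ has dimension $w\ge1$, and put $e=\rho_{w+1}$. Replacing $W$ by a larger irreducible $W'\subset V$ cannot lower the weight. As the $\rho_\nu$ decrease, this gives
$$\deg W\le\deg(W')\,e^{\dim W'-w},$$
which is (4).

Proposition 7 now gives a polynomial of degree less than $Ke=\rho_w$ that vanishes on $X\cap W$ but not on $W$. Replace $W$ by the components of the zero set of this polynomial in $W$. By Bézout's theorem the weight strictly decreases, a contradiction.

So the minimal cover consists of points. Therefore $|X|$ is at most the weight of any cover, and it remains to exhibit one of small weight.

Let $s$ be the number of indices with $\lambda_i<A$. Since $\prod\theta_i=1/A<1$, we have $s\le n-1$. The set $X$ lies in
$$\{x\in T:\ x^{v_i}=a^{v_i}\text{ whenever }\lambda_i<A\}.$$
This is a union of cosets of a subtorus of dimension $n-s\ge1$. By Bézout's theorem its degree is $O(\prod_{\lambda_i<A}\lambda_i)$.

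By Lemma 6, none of these cosets that meets $X$ is contained in $V$. Intersecting those cosets with $V$ therefore covers $X$ by varieties of dimension $n-1-s$, with the same bound on their total degree. By (2),
$$|X|\ll A^{n-1-s}\prod_{\lambda_i<A}\lambda_i=\frac1A\prod_i\min(A,\lambda_i)\ll\frac N{A^2}\le N^{\frac{n-1}{n+1}}.$$
This proves Theorem 2. ∎

## 5. Proof of Theorem 1

We use induction on $t$, over all fields of characteristic $p$ at once. If $f$ has at most two terms, its root set is empty or a single coset, so $R(f)=C(f)$.

Now let $f=\sum_{i=0}^nc_ix^{a_i}$ have exactly $t=n+1\ge3$ terms and at least one root. Let $H$ be the image of $G$ under
$$x\mapsto(x^{a_1-a_0},\dots,x^{a_n-a_0}),$$
and let $\delta$ be the order of the kernel. The root set is a union of cosets of the kernel, so $\delta\le C(f)$.

A root at which no nonempty proper subsum of $f$ vanishes gives a nondegenerate solution $(-c_ix^{a_i-a_0}/c_0)_{i=1}^n$ in a fixed coset of $H$. By Theorem 2, the number of such roots is
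$$\ll_t\delta\,(|G|/\delta)^{1-2/t}\le|G|^{1-2/t}C(f)^{2/t}.$$

Every other root is a common root of $f_1$ and $f_2$, for one of fewer than $2^t$ splittings $f=f_1+f_2$ of the terms into two nonempty groups. Choose exponents $b_1$ and $b_2$ occurring in $f_1$ and $f_2$ respectively. Let $\tau$ be transcendental over $k$, and put
$$\tilde f=x^{-b_1}f_1+\tau x^{-b_2}f_2 .$$
This is a nonzero Laurent polynomial over $k(\tau)$. It has at most $t-1$ terms, because the two constant terms merge. Its roots in $G$ are exactly the common roots of $f_1$ and $f_2$, so $C(\tilde f)\le C(f)$. By induction,
$$R(\tilde f)\ll_t|G|\left(\frac{C(f)}{|G|}\right)^{2/(t-1)}\le|G|^{1-2/t}C(f)^{2/t}.$$
Summing over the splittings completes the proof. ∎
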